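\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\,\llcorner\,}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\real}{\operatorname{Re}}
\newcommand{\sign}{\operatorname{sign}}

\title[Smoothing gradient cycles]{Obstructions to smoothing gradient cycles
and the approximation problem for Monge--Amp\`ere functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

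\begin{document}

\begin{abstract}
We construct an explicit Lipschitz function of three variables, piecewise
linear away from one point, which is Monge--Amp\`ere in the sense of Fu but is
not a limit of $C^2$ functions whose Hessian minors are locally bounded in
$L^1$. The obstruction lies in the links of conical Lagrangian singularities.

We also use special Lagrangian fillings to prove that every Monge--Amp\`ere
function of two variables is such a limit, with convergence of mass. Thus Fu's
strong approximation conjecture is true precisely in dimensions one and two.
\end{abstract}

\maketitle

\section{Introduction}

Let $U$ be an open subset of $\R^n$. The graph of the gradient of a smooth
function on $U$ is a Lagrangian submanifold of $T^*U=U\times\R^n$, whose volume
is controlled by the integrals of the minors of the Hessian. Fu \cite{fu89}
found that for many nonsmooth functions $f$ the graph of $\nabla f$ can be
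completed, in exactly one way, to a Lagrangian integral cycle $\D(f)$ of
locally finite mass. Such functions are called \emph{Monge--Amp\`ere}, and
$\D(f)$ is their \emph{gradient cycle}. They underlie the theory of normal
cycles and curvature measures of singular sets \cite{cc,fu89,pr}.

The usual way to show that $f$ is Monge--Amp\`ere is to write it as a limit of
$C^2$ functions whose gradient graphs have locally bounded volume. One then
says that $f$ is \emph{strongly approximable} \cite{fu11}. Fu's approximation
conjecture, which Fu and Scott \cite[\S1.3]{fs} describe as fundamental,
asserts that every Monge--Amp\`ere function arises in this way. They also state
a version of the conjecture with piecewise linear (PL) approximating functions,
and prove that in the plane the two versions are equivalent.

This paper determines the dimensions in which the conjecture holds. We consider
three questions.
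\begin{enumerate}
\item Is every Monge--Amp\`ere function strongly approximable?
\item Can the approximation be chosen so that the volumes of the gradient
graphs converge to the mass of $\D(f)$?
\item Do smooth and PL approximation produce the same class of functions?
\end{enumerate}
For $n=3$, and hence for all $n\ge3$, the answer to each question is no
(Theorem~\ref{t:counter}). For $n=2$ we answer (1) and (2) positively, with no
Lipschitz or other additional hypothesis on $f$ (Theorem~\ref{t:plane}). The PL
conjecture in the plane follows.

We regard these as desingularization problems for a singular Lagrangian, like
those studied by Haskins and Pacini \cite{hp}. They remove the singular
part of a Lagrangian and try to fill in the resulting boundary. The topology of
the link can obstruct the filling, while in the lowest dimensions the only
obstruction is a winding number.

Both phenomena occur for gradient graphs. In dimension three there is a cone
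whose gradient cycle has no mass over the vertex, but whose link forces every
smoothing to have a definite mass there. One such vertex costs only a finite
amount. The main step is to produce infinitely many of them with finite total
mass, which we do by joining four cones in a closed loop of cobordisms. In
dimension two, the mass of a smoothing is controlled by a degree together with
its local extrema. We find special Lagrangian fillings that create no new
extrema, and the calibration then gives the sharp bound.

The paper is arranged as follows.

Section~\ref{s:non} recalls the definitions, describes the obstruction and
constructs the counterexample. The later sections use only
Section~\ref{ss:ma} from it.

Section~\ref{s:two} studies gradient cycles in dimension two. Its main result,
Proposition~\ref{p:count}, bounds the average number of local extrema of
$f(x)-p\cdot x$ by the mass of $\D(f)$.

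In Section~\ref{s:pbp} we solve a prescribed boundary problem for special
Lagrangian graphs and bound the volume of the solution. In
Section~\ref{s:desing} we improve the bound to convergence of mass.

Appendix~\ref{s:compare} relates our results and methods to earlier work.

\section{Nonsmoothable gradient cycles}\label{s:non}

A gradient cycle records the critical points of the functions $f(x)-p\cdot x$,
counted with signs. Two critical points of opposite sign at the same place are
invisible to it, although a smooth approximation may be unable to cancel them.
We shall see that in dimension three this can happen infinitely often.

\subsection{Monge--Amp\`ere functions and strong approximation}\label{ss:ma}

We use coordinates $(x,p)$ on $U\times\R^n$ and put
$\omega=\sum dx_i\wedge dp_i$. Our reference for currents is Federer
\cite{federer}.

\begin{definition}\label{d:ma}
A function $f\in W^{1,1}_{\loc}(U)$ is \emph{Monge--Amp\`ere} if there is a
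locally integral $n$--current $T$ in $U\times\R^n$ such that
\begin{itemize}
\item[(i)] $\partial T=0$ and $T\res\omega=0$;
\item[(ii)] $T$ has finite mass over each compact subset of $U$;
\item[(iii)] $T(\phi\,dx_1\wedge\dots\wedge dx_n)=\int\phi(x,\nabla f(x))\,dx$
for all $\phi\in C_c(U\times\R^n)$.
\end{itemize}
\end{definition}

By the uniqueness theorem of Fu \cite{fu89} and Jerrard \cite{jerrard} (see
\cite[\S1.2]{fs}) there is at most one such $T$. We denote it by $\D(f)$, and
put $\mu_f(B)=\|\D(f)\|(B\times\R^n)$. Fu's original definition also requires
$f$ to be locally Lipschitz and $T$ to have bounded support over compact sets.
Our counterexample satisfies these stronger conditions.

If $v$ is $C^2$, or is in $W^{2,s}_{\loc}$ with $s>n$, then $\D(v)$ is the
graph of $\nabla v$. The density of $\mu_v$ is then the square root of the sum
of the squares of all minors of $D^2v$, including the empty minor $1$.

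We call $f$ \emph{strongly approximable} if it is the $L^1_{\loc}$ limit of
functions $v_j\in C^2(U)$ for which the measures $\mu_{v_j}$ are locally
uniformly bounded. In that case the Federer--Fleming compactness theorem and
uniqueness show that $f$ is Monge--Amp\`ere and that
\begin{equation}\label{e:compact}
\D(v_j)\to\D(f),\qquad
\int\eta\,d\mu_f\le\liminf_j\int\eta\,d\mu_{v_j}\quad(0\le\eta\in C_c(U));
\end{equation}
see \cite[\S1.3]{fs}. Taking the $v_j$ to be PL instead defines the \emph{PL
strongly approximable} functions.

\begin{lemma}\label{l:uniform}
If $f$ is continuous and the $v_j\in C^2(U)$ approximate it strongly, then
$v_j\to f$ locally uniformly.
\end{lemma}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $K\subset V\Subset U$
with $K$ compact and $V$ open, and take a cubical grid of small mesh $h$. By the
theorems of Fubini and Fatou, we can translate the grid and pass to a
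subsequence of any given subsequence so that the $v_j$ approximate $f$ strongly
on the part of each grid hyperplane in $V$. By induction they converge
uniformly on the boundary of each cell $Q$ meeting $K$. Alexandrov's maximum
principle \cite[Lemma 9.2]{gt} gives
\[
\sup_Q(\pm v_j)\le\sup_{\partial Q}(\pm v_j)
+Ch\Big(\int_V|\det D^2v_j|\Big)^{1/n}.
\]
Along the subsequence, therefore,
$\limsup\sup_K|v_j-f|\le\max_Q\operatorname{osc}_Qf+C'h$, with $C'$ independent
of $h$. The right side tends to zero with $h$.
\end{proof}

We write $u\vee v=\max(u,v)$ and $u\wedge v=\min(u,v)$. We denote by $[u]$ the
function of $(x,s)$ which is $1$ if $u(x)\le s$ and $0$ otherwise. Thus
$[u\vee v]=[u][v]$ and $[u\wedge v]=[u]+[v]-[u\vee v]$. Gradient cycles are
additive in the following sense.

\begin{lemma}\label{l:add}
Let $u,u_1,\dots,u_N$ be locally Lipschitz, and suppose that
$[u]=\sum k_i[u_i]$ with $k_i\in\mathbb Z$. If the $u_i$ are Monge--Amp\`ere
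then so is $u$, and $\D(u)=\sum k_i\D(u_i)$.
\end{lemma}
\begin{proof}
Only (iii) needs to be checked. The hypothesis says that
$\delta_{u(x)}=\sum k_i\delta_{u_i(x)}$ as measures on $\R$, for each $x$. At
almost every $x$, any two of the functions which have the same value also have
the same gradient. Hence $\phi(x,\nabla u)=\sum k_i\phi(x,\nabla u_i)$ almost
everywhere.
\end{proof}

\subsection{Nonsmoothable singularities I}

For the rest of this section $n=3$ and $Q(\rho)=(-\rho,\rho)^3$. Put
$X_0=[0]$ and $X_i=[x_i]$.

\begin{example}\label{ex:g}
Consider the function, homogeneous of degree one,
\[
g(x)=\big(x_3\vee(x_1\wedge x_2\wedge0)\big)\wedge(x_1\vee x_2\vee0).
\]
One checks that
\[
[g]=X_0X_1X_2+X_3(X_0+X_1+X_2-X_0X_1-X_0X_2-X_1X_2).
\]
There is no term of degree four. By Lemma~\ref{l:add}, $\D(g)$ is a combination
of gradient cycles of maxima of at most three linear functions. Each of these
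is invariant under translation along a line, so $\mu_g(\{0\})=0$.
\end{example}

So the link of the Lagrangian cone $\D(g)$ can be filled by currents at no
cost. It cannot be filled so cheaply by gradient graphs. The reason is that the
set $\{x\in S^2:g(x)<p\cdot x\}$ is disconnected for an open set of $p$.

\begin{prop}\label{p:link}
If the functions $v_j\in C^2(Q(3))$ approximate $g$ strongly, then
\[
\liminf_j\int_{Q(2)}|\det D^2v_j|\ge\tfrac16 .
\]
\end{prop}
\begin{proof}
Put $p_0=1-p_1-p_2-p_3$ and $P=\{p:p_0,p_1,p_2,p_3>0\}$, a simplex of volume
$1/6$. For $p\in P$ let $z_0=-p\cdot x$ and $z_i=x_i-p\cdot x$. Then
$\sum_{i=0}^3p_iz_i=0$ and
\[
g-p\cdot x=\big(z_3\vee(z_0\wedge z_1\wedge z_2)\big)\wedge(z_0\vee z_1\vee z_2).
\]
If this is negative then either $z_3<0$, or $z_0,z_1,z_2<0$ and hence $z_3>0$.
So the plane $\{z_3=0\}$ misses the set $\{g<p\cdot x\}$. This plane separates
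$x^+=(0,0,1)$ from $x^-=(-1,-1,-1)$, where $g-p\cdot x$ takes the values $-p_3$
and $-p_0$.

By Fubini's theorem there are boxes $B_j=\prod[-a_i,b_i]$, with
$1\le a_i,b_i\le2$ depending on $j$, such that
$\int_F|\det D^2(v_j|_F)|\le C$ for every face $F$ of $B_j$ of dimension $1$ or
$2$. Fix $\eta>0$. By Lemma~\ref{l:uniform}, $|v_j-g|<\eta$ on $B_j$ for large
$j$.

Let $p\in P$ satisfy $p_0,p_3\ge2\eta$, and put $H=v_j-p\cdot x$. The points
$x^\pm$ lie in different components of $B_j\cap\{H\le-\eta\}$. They lie in the
same component of $B_j\cap\{H\le\eta\}$, since $H<\eta$ on the segments joining
them to $0$. It follows that $H$ has a critical point with $|H|\le\eta$ on some
open face of $B_j$, where we count the interior and the vertices as faces.
Indeed, otherwise a partition of unity gives a vector field tangent to all
faces along which $H$ decreases on $\{|H|\le\eta\}$, and its flow retracts the
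second set onto the first.

Suppose the critical point $x$ lies on a proper face $F$. The component of $p$
tangent to $F$ is $\nabla(v_j|_F)(x)$. The component of $x$ normal to $F$ has
length at least $1$, so the inequality $|v_j(x)-p\cdot x|\le\eta$ confines the
normal component of $p$ to a slab of width $2\eta$. By the area formula on $F$,
the set of such $p\in P$ has measure at most $C\eta$, with $C$ independent of
$j$ and $\eta$. Every other $p$ under consideration is a value of $\nabla v_j$
in $Q(2)$. Hence $\int_{Q(2)}|\det D^2v_j|\ge\frac16-C\eta$ for large $j$.
\end{proof}

\subsection{A loop of cobordisms between cones}

We want a function of finite mass which contains infinitely many copies of the
vertex of $g$. To keep the mass finite we insert each copy into a transition
between two other cones. Let $\tau$ exchange $x_2$ and $x_3$, and define
\[
c=(x_2\vee x_3)\wedge(x_1\vee x_2\vee0),\qquad c'=c\wedge(x_3\vee0).
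\]
We shall pass from $c$ to $c'$ and then from $c'$ to $c\circ\tau$. Given
$0<r\le1$ and $0<\kappa\le\frac12$, put
\[
b_1=r\vee|x|_\infty,\qquad b_2=2r\vee|x|_\infty,\qquad a=\kappa(b_2-b_1).
\]
The PL function $a$ is nonnegative, equals $\kappa r$ on $Q(r)$, and vanishes
outside $Q(2r)$.

\begin{lemma}\label{l:cheap}
Let $m$ be the maximum of at most three of the functions $0,x_1,x_2,x_3$, and
let $\tilde m$ be obtained by adding $a$ or $-a$ to one of them. Then $m$ and
$\tilde m$ are Monge--Amp\`ere, their cycles are supported in $\{|p|\le C\}$,
and
\[
\mu_m(Q(3r))+\mu_{\tilde m}(Q(3r))\le C(r+\kappa),
\]
where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
We have
$(\ell_1+a)\vee\ell_2\vee\ell_3
=\big((\ell_1+\kappa b_2)\vee(\ell_2+\kappa b_1)\vee(\ell_3+\kappa b_1)\big)-\kappa b_1$,
and similarly with $-a$. So each of $m,\tilde m$ has the form $v-v'$, where $v$
and $v'$ are convex and $\nabla(v+v')$ takes values in the
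$2\kappa$--neighbourhood $N$ of a fixed, possibly degenerate, triangle. These
properties survive mollification.

For smooth $v,v'$ put $B=D^2(v+v')$. Since $-B\le D^2(v-v')\le B$, we can write
$D^2(v-v')=B^{1/2}YB^{1/2}$ with $\|Y\|\le1$. So each of its minors is at most
$\det(I+B)$ in absolute value. The map $x+\nabla(v+v')$ is injective, and hence
\[
\int_{Q(3r)}\det(I+B)\le|Q(3r)+N|\le C(r+\kappa).
\]
The same argument gives a bound on every cube. Now apply \eqref{e:compact}.
\end{proof}

The two transitions are the functions
\begin{align*}
w&=c\wedge\big((x_2-a)\vee x_3\vee0\big),\\
w'&=(x_2\vee x_3)\wedge(x_1\vee x_3\vee0)\wedge(x_3\vee a)\wedge(x_1\vee x_2\vee a).
\end{align*}

\begin{lemma}\label{l:cob}
These functions have the following properties.
\begin{itemize}
\item[(i)] $w=c$ outside $Q(2r)$, and $w=c'$ on $Q(\kappa r)$.
\item[(ii)] $w'=c'$ outside $Q(2r)$, and $w'=c\circ\tau$ on $Q(\kappa r)$.
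\item[(iii)] With $z=\kappa r(1,1,1)$, we have $w'(x)=\kappa r+g(x-z)$ on
$z+Q(\kappa r/4)$.
\item[(iv)] Each of $[w]-[c]$ and $[w']-[c']$ is a sum of at most four terms
$\pm([\tilde m]-[m])$, with $m,\tilde m$ as in Lemma~\ref{l:cheap}.
\end{itemize}
\end{lemma}
\begin{proof}
Where $a=0$, the last term of $w$ is at least $x_2\vee x_3$, and the second term
of $w'$ is at least the third. On $Q(\kappa r)$ we have $x_i<a$, so the last
term of $w$ is $x_3\vee0$, and the last two terms of $w'$ exceed the first. This
proves (i) and (ii). On $z+Q(\kappa r/4)$ we have $a=\kappa r$ and $x_i>0$, so
\[
w'=\big(x_3\vee(x_1\wedge x_2\wedge a)\big)\wedge(x_1\vee x_2\vee a).
\]
This is (iii).

For (iv) we claim that
\begin{align*}
[w]-[c]&=([x_2-a]-X_2)\,X_0X_3,\\
[w']-[c']&=([a]-X_0)\,(X_3+X_1X_2-X_1X_3-X_2X_3).
\end{align*}
In each line both sides vanish when the first factor on the right does. The
remaining case of the first line is $x_2-a\le s<x_2$, where $[c]=0$ and
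$[w]=X_0X_3$. The remaining case of the second is $0\le s<a$, where
\[
[w']=X_1X_3+X_2X_3-X_1X_2X_3,\qquad [c']=X_3+X_1X_2-X_1X_2X_3 .
\]
The cubic terms cancel, and the claim follows.
\end{proof}

\subsection{Nonsmoothable singularities II}

\begin{theorem}\label{t:counter}
There is a Lipschitz function $f$ on $\R^3$, piecewise linear away from the
origin, such that
\begin{itemize}
\item[(i)] $f$ is Monge--Amp\`ere and PL strongly approximable;
\item[(ii)] $f$ is not strongly approximable on any neighbourhood of the origin.
\end{itemize}
For $n>3$, the function $f(x_1,x_2,x_3)$ on $\R^n$ also has properties (i)
and (ii).
\end{theorem}
\begin{proof}
Put $\kappa_k=2^{-k}$, $r_1=1$ and $r_{k+1}=\kappa_kr_k/4$. Let $w_k$ be
\[
w,\quad w',\quad w\circ\tau,\quad w'\circ\tau
\qquad\text{for}\quad k\equiv1,2,3,0\pmod 4,
\]
formed with the parameters $r_k,\kappa_k$. By Lemma~\ref{l:cob}(i) and (ii), the
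cone which agrees with $w_k$ on $Q(\kappa_kr_k)$ is the one which agrees with
$w_{k+1}$ outside $Q(2r_{k+1})$. We can therefore set $f_0=c$, and let $f_k$
equal $w_k$ on $Q(2r_k)$ and $f_{k-1}$ elsewhere. The $f_k$ are PL and uniformly
Lipschitz, and they are eventually constant in $k$ near each $x\ne0$. Let $f$ be
their limit.

By Lemma~\ref{l:add}, $c$ is Monge--Amp\`ere, since convex PL functions are.
Lemma~\ref{l:cob}(iv) expresses $[f_k]-[f_{k-1}]$ as a sum of at most four terms
$\pm([\tilde m]-[m])$. So each $f_k$ is Monge--Amp\`ere, and
\[
\D(f_k)-\D(f_{k-1})=\sum\pm\big(\D(\tilde m)-\D(m)\big).
\]
By uniqueness, the right side vanishes over the complement of
$\overline{Q(2r_k)}$. By Lemma~\ref{l:cheap} its mass is at most
$C(r_k+\kappa_k)$, which is summable. Hence $\D(f_k)$ converges in mass to a
Lagrangian integral cycle supported in $\{|p|\le C\}$. The limit satisfies
Definition~\ref{d:ma}(iii) for $f$ by dominated convergence. This proves (i).

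For $k\equiv2\pmod4$ consider the cube
$\kappa_kr_k(1,1,1)+Q(\kappa_kr_k/4)$. It is disjoint from $Q(2r_{k+1})$, so
$f=w_k$ on it. By Lemma~\ref{l:cob}(iii), $f$ is a translate of $g$ there. These
cubes are pairwise disjoint and converge to the origin.

Suppose that functions $v_j$ approximate $f$ strongly near the closure of a ball
$B$ centred at $0$. The integral of $|\det D^2v|$ is invariant under the
rescaling $v\mapsto\lambda^{-1}v(\lambda\,\cdot)$. By Proposition~\ref{p:link},
each of the infinitely many cubes in $B$ contributes at least $1/6$ to
$\liminf\int_B|\det D^2v_j|$. This contradiction proves (ii).

For $n>3$, property (i) follows by taking products with the zero section over
$\R^{n-3}$. By the theorems of Fubini and Fatou, a strong approximation would
have a subsequence restricting to a strong approximation of $f$ on some slice
parallel to $\R^3$. This is impossible.
\end{proof}

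\begin{remark}
The following description suggested the construction, although we have not used
it. A cone built from $0,x_1,x_2,x_3$ by maxima and minima determines a
simplicial complex on four vertices, whose faces are the sets of variables that
can be at most $s$ while the cone exceeds $s$. The mass over the vertex is
proportional to the absolute value of the reduced Euler characteristic. The
complex of $g$ is the disjoint union of a circle and a point. Those of $c$ and
$c'$ are homotopy circles, and $w$ performs an elementary collapse. The
transition $w'$ adds two simplices which cancel in the Euler characteristic but
do not form a collapsing pair.
\end{remark}

\section{Gradient cycles in dimension two}\label{s:two}

From now on $U\subset\R^2$, $f$ is Monge--Amp\`ere and $T=\D(f)$.
Definition~\ref{d:ma} describes $T$ only where it projects nondegenerately to
$U$. We need to show that the rest of $T$ detects the local extrema of $f$.

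\subsection{Preliminary considerations}

Let $\chi_R(p)=\chi(p/R)$ be a cutoff and let $\phi\in C_c^\infty(U)$. Applying
$\partial T=0$ to $\phi(x)\chi_R(p)p_j\,dx_i$ and letting $R\to\infty$ shows that
the second derivatives of $f$ are measures. So $G=\nabla f$ lies in
$BV_{\loc}\subset L^2_{\loc}$. We use the following known facts.
\begin{itemize}
\item[A.] A function of two variables whose Hessian is a measure is continuous
\cite{demengel}, and it maps $\HH^1$--null sets to null sets \cite{bkk}.
\item[B.] At $\HH^1$--almost every $x$, $G$ has approximate one-sided limits
$G^\pm(x)$, which coincide off the jump set. They agree almost everywhere with
the two traces of $G$ on any $C^1$ curve. On almost every line parallel to an
axis they are the one-sided limits of the restriction of $G$
\cite[\S3.7, \S3.11]{afp}.
\item[C.] An integral $1$--current of finite mass is a countable sum of simple
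Lipschitz arcs and loops, with additivity of the mass and of the boundary mass
\cite[4.2.25]{federer}, \cite{bdp}.
\end{itemize}
Let $I_G(x)$ denote the segment joining $G^-(x)$ to $G^+(x)$.

The restriction of $f$ to a regular $C^1$ curve is absolutely continuous, with
derivative $G^+\cdot e=G^-\cdot e$ in the tangent direction $e$. To see this,
apply the chain rule on almost every nearby translate of the curve and pass to
the limit using A and B.

\subsection{Slices of the gradient cycle}

\begin{lemma}\label{l:fibre}
We have $p\in I_G(x)$ at $\|T\|$--almost every point $(x,p)$ where some
$dx_i\wedge dp_j$ is nonzero on the tangent plane of $T$.
\end{lemma}
\begin{proof}
Let $T_t$ be the slice of $T$ by $x_1=t$. Let $\Gamma_t$ be the graph of the $BV$
function $y\mapsto G(t,y)$, completed by segments at the jumps. By symmetry, the
coarea formula and B, it suffices to show that $T_t=\Gamma_t$ for almost every
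$t$.

We first claim that, for almost every $t$, the tangent direction of $T_t$ is
almost everywhere constant on each fibre $\{(t,y)\}\times\R^2$. Up to a null
set, the part of $T$ on which some $dx_1\wedge dp_j$ is nonzero is covered by
countably many $C^1$ surfaces, each parametrized by $(t,s)=(x_1,p_j)$ for $j=1$
or $2$. On such a surface write $x_2=\xi(t,s)$. Almost every point of $T_t$ in a
given fibre has a tangent vector of the form $(0,e)$ and lies on one of these
surfaces. The Lagrangian condition gives $e\perp(1,\partial_t\xi)$. For two of
the surfaces, the set
\[
\{(t,s,s'):\xi(t,s)=\xi'(t,s'),\ \partial_t\xi(t,s)\ne\partial_t\xi'(t,s')\}
\]
meets each line parallel to the $t$--axis in a discrete set, so it is null. The
claim follows from Fubini's theorem.

For almost every $t$, Definition~\ref{d:ma}(iii) shows that the cycle
$Z=T_t-\Gamma_t$ satisfies $Z\res dx_2=0$. By C it is a sum of cycles $Z_y$ of
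finite mass lying in countably many fibres. In such a fibre, $T_t$ is the sum of
$Z_y$ and the oriented segment $I_G(t,y)$, and it has a constant direction $e$.
The constant form $e^\perp\cdot dp$ vanishes on this sum and on the cycle $Z_y$.
Hence the segment is parallel to $e$, and so $Z_y$ has constant direction. A
cycle of finite mass with constant direction is zero.
\end{proof}

Let $S_q$ be the slice of $T$ by $p_2=q$. For almost every $q$ it is an integral
cycle with finite mass over compact sets. For open $V\Subset U$,
\begin{equation}\label{e:slice}
\int_\R\Big(\int_{S_q\cap\{x\in V\}}|dp_1|\Big)dq\le\mu_f(V).
\end{equation}
Since $S_q=\pm\partial(T\res\{p_2>q\})$, Definition~\ref{d:ma}(iii) gives
\begin{equation}\label{e:stokes}
S_q(\phi\,dx_1)=\pm\int_{\{\partial_2f>q\}}\partial_2\phi\,dx
\end{equation}
for $\phi\in C^\infty_c(U)$. By mollification this holds for all
$\phi\in C_c(U)\cap W^{1,1}$.

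\begin{lemma}\label{l:lift}
For almost every $q$ the following holds. Decompose the part of $S_q$ over a
rectangle into curves as in C, and let $(x(s),p(s))$ be one of them,
parametrized by arc length. Then $f(x(s))$ is Lipschitz, with derivative
$p\cdot x'$.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:fibre} and the coarea formula, for almost every $q$ we have
$p(s)\in I_G(x(s))$ at almost every $s$ with $x'(s)\ne0$. Up to a null set,
$\{x'\ne0\}$ is a disjoint union of measurable sets $A_k$, on each of which $x$
agrees with a regular $C^1$ curve. So on $A_k$ the function $F=f\circ x$ agrees
with an absolutely continuous function whose derivative there is
$G^\pm\cdot x'=p\cdot x'$.

Let $N$ be the complement of the $A_k$. Then $\HH^1(x(N))=0$, and so $F(N)$ is
null by A. For every interval $I$ it follows that
\[
|F(I)|\le\sum_k\int_{I\cap A_k}|p\cdot x'|\le|I|\sup|p|.
\]
As $F$ is continuous, it is Lipschitz. Finally, both $F'$ and $p\cdot x'$ vanish
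almost everywhere on $N$.
\end{proof}

\subsection{The number of local extrema}

Fix an open set $V\Subset U$ and a value of $q$ for which the preceding
statements hold, and put $h=f-qx_2$. Given a compact interval $J=[y_0,y_1]$,
define
\[
M(t)=\max_{y\in J}h(t,y)\qquad\text{on}\quad I=\{t:\{t\}\times J\subset V\}.
\]
Let $O\subset I$ be the open set where $M(t)>h(t,y_0)\vee h(t,y_1)$. For
$B\subset I$, let $\nu(B)$ be the integral of $|dp_1|$ over the part of $S_q$
lying over $B\times(y_0,y_1)$.

\begin{lemma}\label{l:concave}
In the sense of distributions, $-M''\le8\nu$ on $O$.
\end{lemma}
\begin{proof}
Let $t$ range over a compact subset of $O$, and let $r$ be small. Let $\ell$ be
the affine function agreeing with $M$ at $t\pm r$. Put $H=h-\ell(x_1)$ and
$W=[t-r,t+r]\times J$. Then $H\le0$ on $\partial W$, so the function
$H_+=H\vee0$ on $W$, extended by zero, is continuous and in $W^{1,1}$.

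Let $\zeta$ be a smooth nondecreasing function on $[t-r,t+r]$ which increases
from $0$ to $1$. Since $\partial_2H=\partial_2f-q$, equation \eqref{e:stokes}
gives
\begin{equation}\label{e:lower}
|S_q(H_+\,d\zeta(x_1))|=\int\zeta'(x_1)(\partial_2H_+)_+\,dx
\ge\int\zeta'(x_1)\max_yH_+(x_1,y)\,dx_1 .
\end{equation}

Decompose $S_q$ into curves over a slightly larger rectangle. Their parts over
$W\cap\{H>0\}$ form a countable family of loops, and of arcs with $H=0$ at both
ends. Let $\gamma$ be one of these. By Lemma~\ref{l:lift}, $dH=\theta\,dx_1$
along $\gamma$, where $\theta=p_1-\ell'$. In particular
$\int_\gamma\theta\,dx_1=0$.

Subtract from a primitive of $\zeta$ an affine function with slope in $[0,1]$, so
that the difference $\beta(x_1)$ vanishes at the ends of $\gamma$, or at some
point of $\gamma$ if it is a loop. Then $|\beta'|\le1$, so $|\beta|\le2r$.
Integrating by parts twice,
\[
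\int_\gamma H\,d\zeta=-\int_\gamma\zeta\,\theta\,dx_1
=-\int_\gamma\theta\,d\beta=\int_\gamma\beta\,dp_1 .
\]
Summing over $\gamma$ shows that the left side of \eqref{e:lower} is at most
$2r\,\nu([t-r,t+r])$. Letting $\zeta'$ concentrate at $t$, we obtain
\[
2M(t)-M(t-r)-M(t+r)\le4r\,\nu([t-r,t+r]).
\]
Divide by $r^2$ and let $r\to0$.
\end{proof}

\begin{prop}\label{p:count}
Let $N_V(p)$ be the number of strict local maxima and minima of
$f(x)-p\cdot x$ in the open set $V\Subset U$. Then
\[
\int_{\R^2}N_V(p)\,dp\le32\,\mu_f(V).
\]
\end{prop}
\begin{proof}
The function $N_V$ is Borel, since it counts the points in the sections of a
Borel set with countable sections. Since $-f$ is Monge--Amp\`ere with
$\mu_{-f}=\mu_f$, it suffices to bound the number $N^+$ of maxima, with constant
$16$.

Fix $q$ as above. Form $M_{ik}$, $O_{ik}$ and $\nu_{ik}$ from the interval
$J_{ik}=[\frac{i-1}k,\frac{i+1}k]$. Let $n_{ik}(p_1)$ be the number of strict
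local maxima of $M_{ik}(t)-p_1t$ in $O_{ik}$. By Lemma~\ref{l:concave}, $M_{ik}'$
is locally $BV$ on $O_{ik}$, with negative variation at most
$8\nu_{ik}(O_{ik})$. Near each such maximum $M'_{ik}$ crosses the level $p_1$
downwards. The Banach indicatrix formula therefore gives
$\int n_{ik}\,dp_1\le8\nu_{ik}(O_{ik})$.

Let $(t,y)$ be a strict local maximum of $f-p_1x_1-qx_2$ in $V$. If $k$ is large
and $y$ is interior to $J_{ik}$, then $t\in O_{ik}$ and $t$ is counted by
$n_{ik}(p_1)$. Any finite set of such maxima yields distinct pairs $(i,t)$ when
$k$ is large. Hence $N^+(p_1,q)\le\liminf_k\sum_in_{ik}(p_1)$.

For fixed $k$ each point is interior to at most two of the $J_{ik}$. So Fatou's
lemma gives
\[
\int N^+(p_1,q)\,dp_1\le16\int_{S_q\cap\{x\in V\}}|dp_1| .
\]
Now integrate over $q$ and use \eqref{e:slice}.
\end{proof}

\section{The prescribed boundary problem in $\R^4$}\label{s:pbp}

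Identify $T^*\R^2$ with $\C^2$ by $z=x+ip$, and let $\Omega=dz_1\wedge dz_2$. The
form $\real\Omega=dx_1\wedge dx_2-dp_1\wedge dp_2$ is the special Lagrangian
calibration \cite{hl}. On the graph of $\nabla u$ it restricts to
$(1-\det D^2u)\,dx$, while the area density is
\begin{equation}\label{e:area}
\A(u)=\sqrt{(1-\det D^2u)^2+(\Delta u)^2}.
\end{equation}
Thus the graph is special Lagrangian exactly where $u$ is harmonic.

We shall keep only a part of $T$ which becomes a graph after a small shear, and
fill in its boundary with special Lagrangian pieces. An obstacle problem selects
the part to be kept.

\subsection{Special Lagrangian fillings}

Fix open sets $V\Subset V'\Subset U$, where $V$ has smooth boundary. For small
$\delta,\eps>0$ define
\[
\psi_-(x)=\max_{y\in\overline{V'}}\Big(f(y)-\frac{|y-x|^2}{2\eps}\Big)-\delta,
\qquad
\psi_+(x)=\min_{y\in\overline{V'}}\Big(f(y)+\frac{|y-x|^2}{2\eps}\Big)+\delta .
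\]
For $x\in\overline V$ the extremal points satisfy $|y-x|\le C\sqrt\eps$. Hence
$\psi_\pm\to f\pm\delta$ uniformly on $\overline V$ as $\eps\to0$. Moreover
$f-\delta\le\psi_-$ and $\psi_+\le f+\delta$. The function
$\psi_-+|x|^2/2\eps$ is convex and $\psi_+-|x|^2/2\eps$ is concave, so
$\Delta\psi_-\ge-2/\eps$ and $\Delta\psi_+\le2/\eps$.

Let $w$ be a mollification of $f$ with $|w-f|\le\delta/2$ on $\overline V$. We
always take $\eps$ so small that $\psi_-<w<\psi_+$ on $\overline V$ and the
extremal points $y$ lie in $V'$.

\begin{lemma}\label{l:fill}
There is a function $u$, lying in $W^{2,s}(V)$ for all $s<\infty$, such that
\begin{itemize}
\item[(i)] $u=w$ on $\partial V$ and $\psi_-\le u\le\psi_+$;
\item[(ii)] $\Delta u\le0$ on $C_-=\{u=\psi_-\}$, $\Delta u\ge0$ on
$C_+=\{u=\psi_+\}$, and $\Delta u=0$ elsewhere;
\item[(iii)] for fixed $\delta$ and $w$, $u$ converges uniformly as $\eps\to0$.
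\end{itemize}
\end{lemma}
\begin{proof}
Let $u$ minimize
\[
\int_V\tfrac12|\nabla u|^2+\tfrac2\eps(\psi_--u)_++\tfrac2\eps(u-\psi_+)_+
\]
in $w+W^{1,2}_0(V)$. The Euler--Lagrange equation gives $|\Delta u|\le2/\eps$, so
$u\in W^{2,s}(V)$. It also gives (ii) on $\{\psi_-\le u\le\psi_+\}$, and
$\Delta u=-2/\eps$ on the open set $\{u<\psi_-\}$. On that set $\psi_--u$ is
positive and subharmonic with zero boundary values, so the set is empty.
Similarly $u\le\psi_+$.

Suppose that the obstacles for two values of $\eps$ differ by at most $k$, and
let $u,u'$ be the two solutions. On $\{u-u'>k\}$ we have $u>\psi_-$ and
$u'<\psi'_+$, so $u-u'$ is subharmonic there. Hence this set is empty. Thus
$|u-u'|\le k$, which proves (iii).
\end{proof}

\begin{lemma}\label{l:contact}
Let $x\in C_-$ and $p=\nabla u(x)$. The maximum defining $\psi_-(x)$ is attained
only at $y=x+\eps p$. If $u-p\cdot x$ has a strict local maximum at $x$, then
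$f-p\cdot x$ has a strict local maximum at $y$. The same statements hold for
$C_+$, with minima and $y=x-\eps p$.
\end{lemma}
\begin{proof}
If $y$ is a maximizer, the function $f(y)-|y-\cdot\,|^2/2\eps-\delta$ touches the
$C^1$ function $u$ from below at $x$. So $p=(y-x)/\eps$. For small $e$,
\[
f(y+e)-f(y)\le\psi_-(x+e)-\psi_-(x)\le u(x+e)-u(x),
\]
which gives the second statement. The case of $C_+$ is symmetric.
\end{proof}

\subsection{The volume of the filling}

\begin{prop}\label{p:bound}
We have $|u-f|\le\delta$ on $V$, and $\mu_u$ is locally bounded in $V$,
uniformly in $\delta$ and $\eps$.
\end{prop}
\begin{proof}
The first statement follows from Lemma~\ref{l:fill}(i). Let
$\eta\in C_c^\infty(V)$ with $0\le\eta\le1$, and put $v=u-w$. Since $\pm v>0$ on
$C_\pm$, Lemma~\ref{l:fill}(ii) gives $(\sign v)\Delta u=|\Delta u|$. By Kato's
inequality $\Delta|v|\ge(\sign v)\Delta v$, therefore,
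\[
\int\eta|\Delta u|\le\int\eta|\Delta w|+2\delta\int|\Delta\eta|\le C.
\]
Here we used that $\Delta f$ is a measure. Next,
\[
\int\eta|\nabla v|^2=\tfrac12\int v^2\Delta\eta-\int\eta\,v\,\Delta v\le C,
\]
so $\nabla u$ is bounded in $L^2_{\loc}(V)$. The identity
\[
\int\eta\det D^2u=-\tfrac12\int\big(\eta_{22}u_1^2-2\eta_{12}u_1u_2+\eta_{11}u_2^2\big)
\]
then bounds the signed integral of the determinant.

It remains to bound its positive part. Off $C_-\cup C_+$ the function $u$ is
harmonic, so $\det D^2u\le0$. At almost every $x\in C_-$ with $\det D^2u>0$, the
Hessian is negative definite. So $u-p\cdot x$ has a strict local maximum at $x$,
where $p=\nabla u(x)$. By Lemma~\ref{l:contact}, $f-p\cdot x$ has one at
$x+\eps p$, and for fixed $p$ this correspondence is injective. The same applies
to $C_+$ and minima. The area formula and Proposition~\ref{p:count} give
\[
\int_V(\det D^2u)_+\le\int N_{V'}(p)\,dp\le32\,\mu_f(V').
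\]
Hence $\int\eta|\det D^2u|\le C$, and \eqref{e:area} completes the proof.
\end{proof}

Mollifications of $u$ converge to it in $W^{2,s}_{\loc}$. So we have the
following consequence.

\begin{corollary}\label{c:bounded}
On every $V\Subset U$, the function $f$ is strongly approximable by smooth
functions.
\end{corollary}

\section{Desingularizations with convergence of mass}\label{s:desing}

We now return to Question (2). Corollary~\ref{c:bounded} allows us to compute the
multiplicity of $T$ at a local extremum. This shows that the part of our graph
which is not special Lagrangian really is a piece of $T$.

\subsection{The multiplicity at a local extremum}

Let $\sigma_p$ be the slice of $T$ over $p\in\R^2$, so that
\[
T(\phi\,dp_1\wedge dp_2)=\int\sigma_p(\phi(\cdot,p))\,dp .
\]
For almost every $p$ it is a locally finite sum of Dirac masses on $U$ with
integer weights.

\begin{lemma}\label{l:mult}
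For almost every $p$, the measure $\sigma_p$ has weight $+1$ at every strict
local extremum of $f-p\cdot x$.
\end{lemma}
\begin{proof}
It suffices to work in an open set $V_0\Subset V\Subset U$. Take smooth $v_j$ as
in Corollary~\ref{c:bounded}. For a regular value $p$ of $\nabla v_j$, the slice
of $\D(v_j)$ is $\sigma^j_p=\sum_{\nabla v_j(x)=p}\sign\det D^2v_j(x)\,\delta_x$.

For $\eta\in C_c^\infty(V_0)$, the functions $p\mapsto\sigma^j_p(\eta)$ are
bounded in $L^1$. By Stokes' theorem their total variation is at most
$C\int|\nabla\eta||D^2v_j|$, which is also bounded. By \eqref{e:compact} and
Rellich's theorem they converge in $L^1_{\loc}$ to $\sigma_p(\eta)$. After passing
to a subsequence, they converge almost everywhere for each $\eta$ in a countable
dense family.

By Fatou's lemma, for almost every $p$ there is a further subsequence along which
$H_j=v_j-p\cdot x$ has a bounded number of critical points in $V_0$, all
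nondegenerate. We may assume that these converge to a finite set $Z$. Along this
subsequence $\sigma_p^j\to\sigma_p$ weakly on $V_0$.

Let $x_0\in V_0$ be a strict local maximum of $H=f-p\cdot x$. Choose a closed
disc $B\subset V_0$ about $x_0$ in which $x_0$ is the only maximum, and which
contains no other point of $Z$ or of the support of $\sigma_p$. Choose $s$ with
$\max_{\partial B}H<s<H(x_0)$, and a smaller closed disc $B'$ about $x_0$ on which
$H>s$.

For large $j$, all critical points of $H_j$ in $B$ lie in $B'$. By
Lemma~\ref{l:uniform} we also have $H_j>s$ on $B'$ and $H_j<s$ on $\partial B$. So
some component of $B\cap\{H_j=s\}$ is a smooth Jordan curve enclosing $B'$. Along
it $\nabla H_j$ is normal and nonzero, so it has winding number $1$. Thus
$\sigma^j_p(B)=1$, and in the limit $\sigma_p(\{x_0\})=1$. Minima are treated in
the same way.
\end{proof}

Let $u$ be as in Lemma~\ref{l:fill}. Define the shears
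$\Phi_\pm(y,p)=(y\pm\eps p,p)$, and let $\Sigma_\pm$ be the preimage under
$\Phi_\pm$ of the graph of $\nabla u$ over $C_\pm$.

\begin{lemma}\label{l:piece}
The current $(\Phi_\pm)_\#(T\res\Sigma_\pm)$ is the graph of $\nabla u$ over
$C_\pm$, with multiplicity one and its standard orientation. If $\eps$ is small
enough, depending on $\delta$ and $w$, then $\Sigma_-$ and $\Sigma_+$ are
disjoint.
\end{lemma}
\begin{proof}
The function $\tilde f(y)=f(y)-|y|^2/2\eps$ is Monge--Amp\`ere, and its cycle is
the image of $T$ under $(y,p)\mapsto(y,q)$, where $q=p-y/\eps$. The base
coordinate of $\Phi_-(y,p)$ is $x=-\eps q$, and $q\mapsto-\eps q$ preserves the
orientation of $\R^2$. So the slices of $(\Phi_-)_\#T$ by $x$ correspond to the
slices of $\D(\tilde f)$ by $q$.

For $x\in C_-$, Lemma~\ref{l:contact} says that $x+\eps\nabla u(x)$ is a strict
local maximum of $\tilde f(y)-q\cdot y$. Apply Lemma~\ref{l:mult} to $\tilde f$.
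For almost every $x\in C_-$, it shows that the slice of $(\Phi_-)_\#T$ over $x$
has weight $+1$ at $(x,\nabla u(x))$. The graph of $\nabla u$ over a null set is
$\HH^2$--null, and two rectifiable sets have the same tangent planes almost
everywhere on their intersection. This proves the first statement for $C_-$. For
$C_+$ use $f+|y|^2/2\eps$.

If $(y,p)\in\Sigma_-\cap\Sigma_+$ then $|\eps p|\le C\sqrt\eps$, and
\[
u(y+\eps p)-u(y-\eps p)=2\delta+\eps|p|^2\ge2\delta .
\]
By Lemma~\ref{l:fill}(iii) this is impossible for small $\eps$.
\end{proof}

\subsection{Smoothing gradient cycles in the plane}

Choose $\delta_j\to0$, and then $\eps_j\to0$ small enough for
Lemma~\ref{l:piece}. Let $u_j$ be the resulting functions. By
Proposition~\ref{p:bound} and \eqref{e:compact}, $\D(u_j)\to T$ over $V$. Since
$f$ need not be Lipschitz, we must check that no mass escapes to infinity in the
fibres.

\begin{lemma}\label{l:tight}
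For every compact $K\subset V$,
\[
\lim_{R\to\infty}\limsup_j\int_{K\cap\{|\nabla u_j|>R\}}\A(u_j)=0 .
\]
\end{lemma}
\begin{proof}
We may assume that $K$ is a disc $B_r$ with $B_{2r}\Subset V$. Write $o(1)$ for
any quantity with $\lim_R\limsup_j|o(1)|=0$, and drop the index $j$. Put
$Z=B_{2r}\cap\{|\nabla u|>R\}$ and $C_*=C_-\cup C_+$.

Since $\nabla u$ is bounded in $L^2(B_{2r})$, we have $|Z|=o(1)$. The shears
preserve $p$, so Lemma~\ref{l:piece} gives
\[
\int_{Z\cap C_*}\A(u)\le C\,\|T\|(V'\times\{|p|>R\})=o(1).
\]
Off $C_*$ we have $|D^2u|^2=2|\det D^2u|$. By the Cauchy--Schwarz inequality and
Proposition~\ref{p:bound}, it follows that $\int_Z|D^2u|=o(1)$.

We can therefore choose $\rho\in(r,2r)$ so that the part of the curve
$\nabla u|_{\partial B_\rho}$ in $\{|p|>R\}$ has length $o(1)$. Its winding number
$d(p)$ is an integer-valued $BV$ function with compact support, and its total
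variation on $\{|p|>R\}$ is at most that length. The relative isoperimetric
inequality outside a disc, whose constant does not depend on $R$, gives
\[
\Big|\int_{Z\cap B_\rho}\det D^2u\Big|=\Big|\int_{|p|>R}d(p)\,dp\Big|
\le\int_{|p|>R}d(p)^2\,dp=o(1).
\]
Finally $\A(u)=1-\det D^2u$ off $C_*$, so
\[
\int_{Z\cap B_\rho}\A(u)\le\int_{Z\cap B_\rho}(1-\det D^2u)
+2\int_{Z\cap C_*}\A(u)=o(1).\qedhere
\]
\end{proof}

\begin{theorem}\label{t:plane}
Let $f$ be a Monge--Amp\`ere function on an open set $U\subset\R^2$. There are
functions $f_j\in C^\infty(U)$ such that $f_j\to f$ locally uniformly,
$\D(f_j)\to\D(f)$, and
\[
\int\eta\sqrt{1+|D^2f_j|^2+(\det D^2f_j)^2}\,dx\longrightarrow\int\eta\,d\mu_f
\qquad\text{for all }\eta\in C_c(U).
\]
\end{theorem}
\begin{proof}
Let $0\le\eta\in C_c(V)$. For a simple $2$--vector $\xi$ put
$E(\xi)=|\xi|-\real\Omega(\xi)$. This is nonnegative because $\real\Omega$ is a
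calibration. It vanishes on the tangent planes to the graph of $\nabla u_j$ off
$C_-\cup C_+$. So Lemma~\ref{l:piece} gives
\[
\int\eta\,d\mu_{u_j}=\D(u_j)(\eta\real\Omega)
+\sum_\pm\int_{\Sigma_\pm}\eta(y\pm\eps_jp)\,
E\big((\Phi_\pm)_*\vec T\,\big)\,d\|T\| .
\]
By Lemma~\ref{l:tight}, the first term converges to $T(\eta\real\Omega)$. The
linear maps $\Phi_\pm$ converge to the identity, and $|\eps_jp|\le C\sqrt{\eps_j}$
on $\Sigma_\pm$. The sets $\Sigma_\pm$ are disjoint and lie over $V'$. Therefore
\[
\limsup_j\int\eta\,d\mu_{u_j}\le T(\eta\real\Omega)+\int\eta\,E(\vec T)\,d\|T\|
=\int\eta\,d\mu_f .
\]
The opposite inequality is \eqref{e:compact}. Thus $\mu_{u_j}\to\mu_f$ weakly on
$V$, and the same holds for suitable mollifications of the $u_j$.

Exhaust $U$ by such sets $V$, extend the approximations to $U$ using cutoff
functions, and take a diagonal sequence.
\end{proof}

\begin{corollary}
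The statement that every Monge--Amp\`ere function of $n$ variables is strongly
approximable is true if and only if $n\le2$. Every Monge--Amp\`ere function of two
variables is also PL strongly approximable.
\end{corollary}
\begin{proof}
For $n=1$ the derivative $f'$ is locally $BV$, and it suffices to mollify. The
other dimensions are covered by Theorems~\ref{t:counter} and~\ref{t:plane}. The
last statement follows because strong approximability and PL strong
approximability are equivalent in the plane \cite[\S1.3]{fs}.
\end{proof}

\appendix
\section{Comparisons with earlier work}\label{s:compare}

\subsection{Lagrangian desingularizations}
Haskins and Pacini \cite{hp} study fillings of a link by special Lagrangian
submanifolds and by Lagrangian immersions. They find links which bound nothing,
and links which bound but have no decaying special Lagrangian filling. In
complex dimensions two and three, they show that the Maslov class is the only
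obstruction to their Prescribed Boundary Problem.

We too test smoothability on the link, and treat
the positive problem as one of filling a boundary. Our fillings must be graphs
and must have controlled volume, so the $h$--principle used in \cite{hp} is not
available. The obstruction in Proposition~\ref{p:link} is accordingly of a
different kind, and it is already present in dimension three.

\subsection{Approximation of Monge--Amp\`ere functions}
Earlier positive results concern particular classes of functions. Pokorn\'y and
Rataj \cite{pr} treat differences of convex functions. Cohen-Steiner and Commaret
\cite{cc} have recently approximated the associated WDC sets by smooth sets with
normal cycles of bounded mass.

In the plane, Brehm and K\"uhnel \cite{bk} smooth PL surfaces with control of the
curvature. Fu and Scott \cite{fs} go in the opposite direction, from $C^{1,1}$
functions to PL functions. Theorem~\ref{t:plane} applies to every planar
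Monge--Amp\`ere function. Example~\ref{ex:g} and Proposition~\ref{p:link} show
that in dimension three no local bound of Brehm--K\"uhnel type holds, whatever
the constant. Theorem~\ref{t:counter} shows that the Fu--Scott equivalence also
fails there.

Our counterexample is PL strongly approximable, so it does not decide the PL
conjecture of \cite{fs} for $n\ge3$.

\subsection{Sources of the techniques}
The difference between counting polyhedral critical points by Euler
characteristics and by Betti numbers goes back to Banchoff \cite{banchoff} and
Kuiper \cite{kuiper}; see also \cite{gkr}. Homotopical obstructions to
approximating graphs of general maps are familiar from the theory of Cartesian
currents \cite{gms}.

The observation that a Lagrangian slice has constant direction in a fibre, used
in Lemma~\ref{l:fibre}, is modelled on the proof of the uniqueness theorem
\cite{fu89,jerrard}. The obstacles $\psi_\pm$ are the sup- and inf-convolutions
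used by Lasry and Lions \cite{ll}. Lemma~\ref{l:fill} is a standard form of the
Lewy--Stampacchia estimate; see \cite{ks}.

\begin{thebibliography}{99}

\bibitem{afp} L Ambrosio, N Fusco, D Pallara, \emph{Functions of bounded
variation and free discontinuity problems}, Oxford Univ. Press (2000)

\bibitem{banchoff} T Banchoff, \emph{Critical points and curvature for embedded
polyhedra}, J. Differential Geom. 1 (1967) 245--256

\bibitem{bdp} P Bonicatto, G Del Nin, E Pasqualetto, \emph{Decomposition of
integral metric currents}, J. Funct. Anal. 282 (2022) 109378

\bibitem{bkk} J Bourgain, M\,V Korobkov, J Kristensen, \emph{On the Morse--Sard
property and level sets of Sobolev and BV functions}, Rev. Mat. Iberoam. 29
(2013) 1--23

\bibitem{bk} U Brehm, W K\"uhnel, \emph{Smooth approximation of polyhedral
surfaces regarding curvatures}, Geom. Dedicata 12 (1982) 435--461

\bibitem{cc} D Cohen-Steiner, A Commaret, \emph{Continuity of the normal cycle
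with respect to $C^0$ topologies}, arXiv:2609.05732

\bibitem{demengel} F Demengel, \emph{Fonctions \`a hessien born\'e}, Ann. Inst.
Fourier 34 (1984) 155--190

\bibitem{federer} H Federer, \emph{Geometric measure theory}, Springer (1969)

\bibitem{fu89} J\,H\,G Fu, \emph{Monge--Amp\`ere functions I, II}, Indiana Univ.
Math. J. 38 (1989) 745--771, 773--789

\bibitem{fu11} J\,H\,G Fu, \emph{An extension of Alexandrov's theorem on second
derivatives of convex functions}, Adv. Math. 228 (2011) 2258--2267

\bibitem{fs} J\,H\,G Fu, R\,C Scott, \emph{Piecewise linear approximation of
smooth functions of two variables}, Adv. Math. 248 (2013) 229--241,
arXiv:1305.2220

\bibitem{gms} M Giaquinta, G Modica, J Sou\v cek, \emph{Cartesian currents in the
calculus of variations I}, Springer (1998)

\bibitem{gt} D Gilbarg, N\,S Trudinger, \emph{Elliptic partial differential
equations of second order}, 2nd edition, Springer (1983)

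\bibitem{gkr} R Grunert, W K\"uhnel, G Rote, \emph{PL Morse theory in low
dimensions}, arXiv:1912.05054

\bibitem{hl} R Harvey, H\,B Lawson, Jr, \emph{Calibrated geometries}, Acta Math.
148 (1982) 47--157

\bibitem{hp} M Haskins, T Pacini, \emph{Obstructions to special Lagrangian
desingularizations and the Lagrangian prescribed boundary problem}, Geom. Topol.
10 (2006) 1453--1521

\bibitem{jerrard} R\,L Jerrard, \emph{Some rigidity results related to
Monge--Amp\`ere functions}, Canad. J. Math. 62 (2010) 320--354

\bibitem{ks} D Kinderlehrer, G Stampacchia, \emph{An introduction to variational
inequalities and their applications}, Academic Press (1980)

\bibitem{kuiper} N\,H Kuiper, \emph{Morse relations for curvature and tightness},
from: ``Proceedings of Liverpool Singularities Symposium II'', Lecture Notes in
Math. 209, Springer (1971) 77--89

\bibitem{ll} J-M Lasry, P-L Lions, \emph{A remark on regularization in Hilbert
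spaces}, Israel J. Math. 55 (1986) 257--266

\bibitem{pr} D Pokorn\'y, J Rataj, \emph{Normal cycles and curvature measures of
sets with d.c.\ boundary}, Adv. Math. 248 (2013) 963--985

\end{thebibliography}

\end{document}
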